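\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\osc}{osc}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}
\title[Measurable recurrence and non-lacunary semigroups]{Measurable recurrence and equidistribution for non-lacunary semigroups of $\N$}
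\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\{k!\,2^m3^n\colon k,m,n\in\N\}$ is a set of measurable recurrence, and hence of topological recurrence. Frantzikinakis, Host, and Kra proved that it is a set of Bohr recurrence and left these two properties open. We obtain the optimal lower bound $\mu(A)^2$ for the averages of $\mu(A\cap T^{-r}A)$ along this set, and also along its image under any integer polynomial with zero constant term. The main tool is a strengthening of the Rudolph--Johnson theorem: a measure that is almost invariant under multiplication by $2$ and $3$, and is not concentrated at one small scale, is close to Lebesgue measure.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Notions of recurrence}
By a \emph{system} $(X,\mu,T)$ we mean a probability space with an invertible measure preserving transformation.

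\begin{definition}
A set $R$ of non-zero integers is a \emph{set of measurable recurrence} if for every system and every set $A$ with $\mu(A)>0$, some $r\in R$ satisfies $\mu(A\cap T^{-r}A)>0$. It is a \emph{van der Corput set} if every probability measure $\sigma$ on $\T=\R/\Z$ whose Fourier coefficients vanish on $R$ satisfies $\sigma(\{0\})=0$ (see~\cite{KM}).
\end{definition}

Asking instead for returns of non-empty open sets in minimal topological systems defines \emph{topological recurrence}, and asking for them only in rotations of tori defines \emph{Bohr recurrence}. We have
$$
\text{van der Corput}\ \Longrightarrow\ \text{measurable}\ \Longrightarrow\ \text{topological}\ \Longrightarrow\ \text{Bohr}.
$$
The first two implications are strict, by results of Bourgain~\cite{Bo} and K\v r\'\i\v z~\cite{Kr}. Whether the third is strict is Katznelson's question~\cite{Kat}.

\subsection{Non-lacunary semigroups}
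Throughout, $p,q\geq2$ are multiplicatively independent integers, meaning that $\log p/\log q\notin\Q$. A multiplicative semigroup of $\N$ is \emph{non-lacunary} if it contains such a pair. The set $\{2^m3^n\}$ contains no multiple of $5$, so it has none of the four properties above; it even fails to be recurrent for some weakly mixing systems~\cite{L}. Frantzikinakis, Host, and Kra~\cite{FHK} proved that $\{k!\,p^mq^n\colon k,m,n\in\N\}$ is a set of Bohr recurrence, as are its images under non-constant integer polynomials vanishing at $0$. They left open whether $\{k!\,2^m3^n\}$ is a set of topological or measurable recurrence (see also~\cite[Section~7]{FM}). Our main result answers both questions.

\begin{theorem}\label{T:rec}
Let $P$ be an integer polynomial with $P(0)=0$. For every system $(X,\mu,T)$ and every measurable set $A$,
$$
\liminf_{M\to\infty}\frac1{M^3}\sum_{k,m,n=1}^M\mu\bigl(A\cap T^{-P(k!\,p^mq^n)}A\bigr)\geq\mu(A)^2 .
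$$
\end{theorem}

The bound is attained by every mixing system when $P$ is non-constant. It is a consequence of the following uniform estimate, where $e(t):=e^{2\pi it}$.

\begin{theorem}\label{T:sums}
For every $D\in\N$,
$$
\liminf_{M\to\infty}\ \inf_{x_1,\ldots,x_D\in\T}\ \operatorname{Re}\,\frac1{M^3}\sum_{k,m,n=1}^M e\Bigl(\sum_{d=1}^D(k!\,p^mq^n)^dx_d\Bigr)\geq0 .
$$
\end{theorem}

\begin{corollary}\label{C:vdc}
Let $S$ be a non-lacunary semigroup of $\N$ and $P$ a non-constant integer polynomial with $P(0)=0$. Then $\{P(k!\,s)\colon k\in\N,\ s\in S\}\setminus\{0\}$ is a van der Corput set. In particular, it is a set of measurable and of topological recurrence.
\end{corollary}

By Furstenberg's correspondence principle, every set of integers of positive upper density therefore contains two elements that differ by some $k!\,2^m3^n$.

Two questions remain open. We do not prove multiple recurrence, which is also asked about in~\cite{FHK}. Also, the Bohr recurrence theorem of~\cite{FHK} allows any set containing multiples of every integer in place of the factorials. Our proof does not, since it uses that $(k+j)!/k!$ is a polynomial in $k$.

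\subsection{A single-scale form of the Rudolph--Johnson theorem}
Averaging a spectral measure over the dilations $p^mq^n$ produces a measure invariant under multiplication by $p$ and $q$. The basic result on such measures is due to Rudolph~\cite{R} and Johnson~\cite{J}. Write $\lambda$ for Lebesgue measure on $\T$.

\begin{theorem*}[Rudolph--Johnson]
A probability measure on $\T$ that is invariant and ergodic under the semigroup generated by $p$ and $q$ either equals $\lambda$ or has zero entropy for multiplication by $p$.
\end{theorem*}

Furstenberg's conjecture that the measures of the second kind are atomic is open. We use the factorials to get around it, and for this we need a statement that is uniform over all measures. Let $\cD_N$ be the partition of $\T$ into the $2^N$ dyadic arcs of length $2^{-N}$.

\begin{definition}
An \emph{$(N,\ve)$-set} is a union of at most $2^{\ve N}$ arcs of $\cD_N$. For a finite measure $\mu$ on $\T$, let $\con_{N,\ve}(\mu)$ be the largest measure of an $(N,\ve)$-set, and let
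$$
\partial\mu:=\norm{p_*\mu-\mu}+\norm{q_*\mu-\mu}.
$$
Here $s_*\mu$ is the image of $\mu$ under $x\mapsto sx$, and the norm is total variation.
\end{definition}

\begin{theorem}\label{T:equi}
There is a constant $C=C(p,q)$ with the following property. Let $\ve,\eta\in(0,1)$, and let $\varphi\colon\T\to[-1,1]$ be continuous with $\int\varphi\,d\lambda=0$. If $N$ is large enough in terms of $p,q,\ve,\eta,\varphi$, then every finite measure $\mu$ on $\T$ satisfies
$$
\Bigl|\int\varphi\,d\mu\Bigr|\leq\con_{N,\ve}(\mu)+\eta\,\mu(\T)+C\eta^{-1}N\,\partial\mu .
$$
\end{theorem}

For example, fix $\rho>0$ and let $Q\to\infty$ through integers coprime to $pq$. Then subsets of $Q^{-1}\Z/\Z$ that have at least $Q^\rho$ elements and are invariant under $p$ and $q$ become equidistributed. The entropy argument in~\cite[Section~1.7]{ELMV}, and its effective form due to Bourgain, Lindenstrauss, Michel, and Venkatesh~\cite{BLMV}, show only that their limit measures dominate $\rho\lambda$.

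The proof of Theorem~\ref{T:equi} combines the Rudolph--Johnson theorem with the $p$-adic Subspace Theorem, and is ineffective. Estimates of Subspace Theorem type across many scales are also used by Kadyrov~\cite{Kad}, who proves that measures invariant under five or more independent multipliers cannot concentrate near $0$ except through an atom.

Theorem~\ref{T:equi} is used as follows. It shows that a failure of equidistribution of the points $k!\,p^mq^nx$, $k,m,n\leq M$, must be caused by $M^{o(1)}$ very short arcs. Now $(k+j)!\,x$ is obtained from $k!\,x$ by multiplying by $(k+1)\cdots(k+j)$, and few values of $k$ can send one of these arcs to another. The only exception is an arc near $0$, and this contributes positively. We carry this out in Section~\ref{S:fact}, deduce the recurrence results in Section~\ref{S:rec}, and prove Theorem~\ref{T:equi} in Section~\ref{S:equi}.

\subsection{Notation}
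We put $\Sigma:=\{p^mq^n\colon m,n\geq0\}$. For $x\in\T$, $\norm x$ is the distance from $x$ to $0$. We write $\log$ for the logarithm to base $2$, $\E$ for the average over a finite set, and $t_+:=\max(t,0)$. Implied constants may depend on $p$ and $q$. Note that
\begin{equation}\label{E:defect}
\norm{s_*\mu-\mu}\leq(\log s)\,\partial\mu\quad\text{for }s\in\Sigma .
\end{equation}

\section{Dilation by factorials}\label{S:fact}
In this section we assume Theorem~\ref{T:equi} and prove the following.

\begin{proposition}\label{P:fact}
Let $d\in\N$ and let $(x_M)$ be any sequence in $\T$. Every weak limit point of the measures $\nu_M:=\E_{1\leq k,m,n\leq M}\,\delta_{k!^dp^mq^nx_M}$ is a convex combination of $\lambda$ and $\delta_0$.
\end{proposition}

We need a classical consequence of Lagrange interpolation.

\begin{lemma}\label{L:lagrange}
Let $P$ be a non-constant monic integer polynomial of degree at most $D$, and let $y,y'\in\T$, $\delta\geq0$, $H>1$. Suppose that more than $D$ integers $k$ in a half-open interval of length $H$ satisfy $\norm{P(k)y-y'}\leq\delta$. Then $\norm{Vy}\leq(D+1)V\delta$ for some integer $1\leq V<H^{D^2}$.
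\end{lemma}

\begin{proof}
Take $\deg P+1$ such integers $k_i$. Put $V:=\prod_{i<j}|k_i-k_j|$ and $c_i:=V/\prod_{j\neq i}(k_i-k_j)$. The $c_i$ are integers with $|c_i|\leq V$, $\sum c_i=0$, and $\sum c_iP(k_i)=V$. Hence $Vy=\sum c_i(P(k_i)y-y')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:fact}]
Let $\varphi\colon\T\to[-1,1]$ be continuous with $\int\varphi\,d\lambda=\varphi(0)=0$, and let $\eta\in(0,1)$. It suffices to show that $\int\varphi\,d\nu_M=O(\eta)$ for all large $M$. We write $\nu:=\nu_M$ and note that $\partial\nu\leq4/M$.

Put $J:=\lceil1/\eta\rceil$, $D:=dJ$, and $\beta:=D^{-2}$. Choose $l_0\geq4$ such that Theorem~\ref{T:equi} holds with $\ve=\beta/12$ for all $N\geq3l_0$, and such that
\begin{equation}\label{E:l0}
2DJ\sum_{l\geq l_0}l\,2^{-\beta l/2}\leq\eta .
\end{equation}
Next choose $\tau_0\geq D+3$ large in terms of $d,\eta,l_0$, and then $\tau_1$ with $\ln(\tau_1/\tau_0)\geq\eta^{-2}$. Finally, $M$ is large in terms of all these.

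\subsubsection*{Splitting the measure}
Let $\cR$ be the set of rationals in $\T$ whose denominator is at most $M$ and coprime to $pq$. Multiplication by $p$ or $q$ maps $\cR$ to itself and preserves denominators. Let $\cM(\tau)$ be the closed $M^{-\tau}$-neighborhood of $\cR$, and put $\gamma:=\log(pq)/\log M$. Since $\int_{\tau_0}^{\tau_1}\nu(\cM(\tau)\setminus\cM(\tau+\gamma))\,d\tau\leq\gamma$, we can fix $\tau\in[\tau_0,\tau_1]$ with
\begin{equation}\label{E:shell}
\nu\bigl(\cM(\tau)\setminus\cM(\tau+\gamma)\bigr)\leq\eta^2\gamma/\tau .
\end{equation}
Write $\cM:=\cM(\tau)$. Distinct rationals with denominators at most $M$ are $M^{-2}$-separated, so each point of $\cM$ is close to a unique element of $\cR$. For $l\geq0$, let $A_l\subset\cM$ be the set where this element has denominator in $[2^l,2^{l+1})$. Let $A_\infty:=\T\setminus\cM$, and let $\mu_l$ be the restriction of $\nu$ to $A_l$.

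For $s\in\{p,q\}$ we have $\norm{s_*\mu_l-\mu_l}\leq\nu(A_l\triangle s^{-1}A_l)+|s_*\nu-\nu|(A_l)$. If $y$ and $sy$ both lie in $\cM$, then they lie in the same $A_l$. Therefore
$$
\sum_{l\leq\infty}\norm{s_*\mu_l-\mu_l}\leq2\nu(\cM\triangle s^{-1}\cM)+\partial\nu\leq4\nu(\cM\setminus s^{-1}\cM)+3\,\partial\nu .
$$
Put $N:=\lceil3\tau\log M\rceil$. Since $\cM(\tau+\gamma)\subset s^{-1}\cM$, estimate~\eqref{E:shell} gives $N\sum_{l\leq\infty}\partial\mu_l=O(\eta^2)$.

We apply Theorem~\ref{T:equi} to each non-zero $\mu_l$ with $l_0\leq l<\infty$, at the scale $3l\leq N$, and to $\mu_\infty$ at the scale $N$. On $A_0$ the function $\varphi$ is uniformly small. We obtain $(3l,\beta/12)$-sets $E_l$ and an $(N,\beta/(12\tau_1))$-set $E_\infty$ such that
$$
\Bigl|\int\varphi\,d\nu\Bigr|\leq\nu(G_1)+\nu(G_2)+\nu(G_3)+O(\eta),
$$
where
$$
G_1:=\bigcup_{1\leq l<l_0}A_l,\qquad G_2:=\bigcup_{l_0\leq l<\infty}(A_l\cap E_l),\qquad G_3:=A_\infty\cap E_\infty .
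$$

To bound $\nu(G)$ for a set $G$, it suffices to bound, uniformly in $x\in\T$, the proportion of $k\leq M$ for which $y_k:=k!^dx$ lies in $G$. We have $y_{k+j}=P_j(k)y_k$ with $P_j(k):=((k+1)\cdots(k+j))^d$. Moreover,
\begin{equation}\label{E:pairs}
\#\{k\leq M\colon y_k\in G\}\leq\frac MJ+1+\sum_{j=1}^J\#\{k\leq M\colon y_k,y_{k+j}\in G\},
\end{equation}
because the values of $k$ that are counted on the left and not in the sum are $J$-separated.

\subsubsection*{The set $G_1$}
Let $k\leq M$, $y_k\in G_1$, and $2^{l_0}\leq j\leq\tau/(4d)$. Then $P_j(k)$ is divisible by every positive integer below $2^{l_0}$, and $P_j(k)\leq M^{\tau/2}$. Hence $\norm{y_{k+j}}\leq M^{-\tau/2}$, and so $y_{k+j}\notin G_1$. Thus at most $2^{l_0}$ out of any $\lfloor\tau/(4d)\rfloor$ consecutive values of $k\leq M$ have $y_k\in G_1$. By the choice of $\tau_0$, we get $\nu(G_1)=O(\eta)$.

\subsubsection*{The set $G_2$}
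Let $\cR_l$ consist of the elements of $\cR$ close to a point of $A_l\cap E_l$. These are $2^{-2l-2}$-separated, so each arc of $E_l$ accounts for at most one of them, and $|\cR_l|\leq2^{\beta l/4}$. Suppose that $j\leq J$ and that $y_k,y_{k+j}\in G_2$ are close to $\rho\in\cR_l$ and $\rho'\in\cR_{l'}$ respectively. Since $\tau\geq D+3$, we have $\norm{P_j(k)\rho-\rho'}<M^{-2}$. Hence $P_j(k)\rho=\rho'$, and in particular $l'\leq l$.

The denominator of $\rho$ is at least $2^l$. By Lemma~\ref{L:lagrange} with $\delta=0$ and $H=2^{\beta l}$, for given $j,\rho,\rho'$ this equation has at most $2DM2^{-\beta l}$ solutions $k\leq M$. For each $l$ there are at most $l\,2^{\beta l/2}$ pairs $(\rho,\rho')$. Now~\eqref{E:l0} and~\eqref{E:pairs} give $\nu(G_2)=O(\eta)$.

\subsubsection*{The set $G_3$}
Let $B$ be the set of points within $M^{-2\tau}$ of a rational whose denominator is at most $M$ and not coprime to $pq$. It is disjoint from $\cM$. Put $s:=(pq)^{\lceil\log M\rceil}\leq M^{2\log(pq)}$ and $i_0:=\tau/(2\log(pq))$. For $1\leq i\leq i_0$ we have $s^iB\subset\cM$. So the preimages of $B$ under $s^i$, $0\leq i\leq i_0$, are disjoint, and~\eqref{E:defect} gives $\nu(B)\leq1/i_0+o(1)=O(\eta)$.

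Every $y\in G:=G_3\setminus B$ satisfies
\begin{equation}\label{E:minor}
\norm{Vy}>M^{-2\tau}\quad\text{for }1\leq V\leq M.
\end{equation}
Fix $j\leq J$, two arcs $I,I'$ of $E_\infty$ that meet $G$, and points $y\in I\cap G$ and $y'\in I'$. If $k\leq M$, $y_k\in I$, and $y_{k+j}\in I'$, then $\norm{P_j(k)y-y'}\leq2(2M)^DM^{-3\tau}$. By Lemma~\ref{L:lagrange} with $H=M^\beta$ and by~\eqref{E:minor}, there are at most $2DM^{1-\beta}$ such $k$. The number of pairs $(I,I')$ is at most $2^{\beta N/(6\tau_1)}\leq M^{2\beta/3}$. Hence~\eqref{E:pairs} gives $\nu(G)=O(\eta)$, which finishes the proof.
\end{proof}

\section{Proof of the recurrence results}\label{S:rec}
\subsection{Separating the powers}
For $s\in\Sigma$, define $T_s\colon\T^D\to\T^D$ by $T_sx:=(sx_1,s^2x_2,\ldots,s^Dx_D)$. The next lemma is needed only for non-linear polynomials. Its proof adapts Hochman's proof~\cite{Hoc} of Host's theorem~\cite{Ho}.

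\begin{lemma}\label{L:host}
Let $\nu$ be a probability measure on $\T^D$ that is invariant under $T_s$ for all $s\in\Sigma$. If one of its $D$ marginals is $\lambda$, then $\int e(x_1+\cdots+x_D)\,d\nu=0$.
\end{lemma}

\begin{proof}
Let $\cP_n=\bigvee_{i<n}T_p^{-i}\cP_1$ be the partition of $[0,1)^D$ into boxes with sides $p^{-n},p^{-2n},\ldots,p^{-Dn}$, and put
$$
\pi(n,u):=\int\frac{\nu(\cP_{n+u}(x))}{\nu(\cP_n(x))}\,d\nu(x).
$$
On the natural extension of $(\T^D,\nu,T_p)$, let $F$ be the information function of $\cP_1$ conditioned on the past. By martingale convergence and the chain rule, $\lim_n\pi(n,u)=\int2^{-\sum_{i<u}F\circ T_p^i}$. The ergodic averages of $F$ converge to the entropy of the ergodic component. This entropy is almost surely positive, because almost every component still has $\lambda$ as a marginal. Hence $\lim_u\lim_n\pi(n,u)=0$.

Fix $u$. For $t\in[1,2]$, let $s_n(t)$ be the least element of $\Sigma$ that is at least $tp^{n+u}$. The ratios of consecutive elements of $\Sigma$ tend to $1$~\cite[Lemma~IV.1]{F}, so $s_n(t)/p^{n+u}\to t$ uniformly. By invariance and the Cauchy--Schwarz inequality, $|\int e(x_1+\cdots+x_D)\,d\nu|^2$ is at most
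$$
\sum_{B\in\cP_n,\ \nu(B)>0}\frac1{\nu(B)}\iint_{B\times B}\int_1^2e\Bigl(\sum_ds_n(t)^d(x_d-x'_d)\Bigr)\,dt\,d\nu(x)\,d\nu(x').
$$
Put $\alpha_d:=p^{d(n+u)}(x_d-x_d')$, so that $|\alpha_d|\leq p^{du}$. As $n\to\infty$, the inner integral equals $\int_1^2e(\sum_d\alpha_dt^d)\,dt+o(1)$, uniformly. Given $\eta>0$, van der Corput's lemma provides an integer $V=V(\eta,D)$ such that the last integral has modulus at most $\eta$ unless $|\alpha_d|\leq V$ for all $d$. In that case the positions of the boxes of $\cP_{n+u}$ containing $x$ and $x'$ differ by at most $V$ in each coordinate. By $ab\leq(a^2+b^2)/2$, such pairs have total weight at most $(2V+1)^D\pi(n,u)$. Now let $n\to\infty$, then $u\to\infty$, and then $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:sums}}
Let $x_M\in\T^D$ be arbitrary, and let $\nu$ be a weak limit point of the distributions of $((k!\,p^mq^n)^dx_{M,d})_{d\leq D}$, where $k,m,n$ are uniform in $\{1,\ldots,M\}$. It suffices to show that $\int e(x_1+\cdots+x_D)\,d\nu\geq0$.

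The measure $\nu$ is invariant under all $T_s$. By Proposition~\ref{P:fact}, applied with $p^d,q^d$ in place of $p,q$, its $d$-th marginal is a convex combination of $\lambda$ and $\delta_0$. Each set $\{x_d=0\}$ is contained in its preimage under $T_s$, so it is invariant up to a null set. Therefore the restriction of $\nu$ to $\{x_1=\cdots=x_{d-1}=0,\ x_d\neq0\}$ is invariant. Its $d$-th marginal is absolutely continuous and invariant under multiplication by $p^d$, so it is a multiple of $\lambda$. By Lemma~\ref{L:host}, these $D$ restrictions contribute nothing to the integral, which is thus equal to $\nu(\{0\})\geq0$. \qed

\subsection{Proofs of Theorem~\ref{T:rec} and Corollary~\ref{C:vdc}}
By Theorem~\ref{T:sums}, every finite measure $\sigma$ on $\T$ satisfies
$$
\liminf_{M\to\infty}\ \operatorname{Re}\ \E_{1\leq k,m,n\leq M}\int e\bigl(P(k!\,p^mq^n)x\bigr)\,d\sigma(x)\geq\sigma(\{0\}).
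$$
The spectral measure of $\mathbf 1_A$ has mass at least $\mu(A)^2$ at $0$, and Theorem~\ref{T:rec} follows. If $P$ is non-constant, then $P(k!\,p^mq^n)=0$ for only finitely many triples $(k,m,n)$. Taking $p,q\in S$, we get Corollary~\ref{C:vdc} from the same inequality. \qed

\section{Proof of the equidistribution result}\label{S:equi}
This section is independent of Sections~\ref{S:fact} and~\ref{S:rec}.

\subsection{A reduction}
For a probability measure $\mu$ on $\T$ and $w\in\N$, put
$$
f_w(x):=\min\Bigl(1,-\frac1w\log\mu(\cD_w(x))\Bigr),
$$
where $\cD_w(x)$ is the arc of $\cD_w$ containing $x$. The function $f_w$ is always defined from the measure against which it is integrated. We show that small values of $f_w$ persist when $w$ increases. The first proposition covers arbitrarily many scales, but only on average over the last few.

\begin{proposition}\label{P:many}
Let $\mu_n$ be probability measures on $\T$, and let $w_n<w_n'$ be powers of $2$ with $w_n\to\infty$ and $w_n'\,\partial\mu_n\to0$. Let $\Phi\in C^2([0,1])$ be non-increasing and let $\theta>0$. Then there is $r\in\N$ such that, along a subsequence,
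$$
\liminf_{n\to\infty}\ \E_{0\leq l<r}\int\bigl(\Phi(f_{2^lw_n'})-\Phi(f_{2^lw_n})\bigr)\,d\mu_n\geq-\theta .
$$
\end{proposition}

The second allows us to pass to a prescribed final scale.

\begin{proposition}\label{P:few}
There is $C_0=C_0(p,q)\geq1$ with the following property. For all $\theta\in(0,1)$ and $\rho\geq16$ there is $w_0$ such that, if $w\geq w_0$ and $16w\leq N\leq\rho w$, then every probability measure $\mu$ and every $\ve>0$ satisfy
$$
\con_{w,\ve}(\mu)\leq\con_{N,\,C_0\ve/\theta+3w/N}(\mu)+\theta+C_0\theta^{-1}N\,\partial\mu .
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:equi} assuming Propositions~\ref{P:many} and~\ref{P:few}]
Put $C:=4C_0$ and $\theta:=\eta/4$. Suppose that the inequality fails for probability measures $\mu_n$ and integers $N_n\to\infty$. Then $N_n\,\partial\mu_n\leq1$, so we may assume that $\mu_n$ converges weakly to a measure $\mu$ invariant under $p$ and $q$. By the ergodic decomposition and the Rudolph--Johnson theorem, $\mu=(1-c)\lambda+c\mu'$, where $c\in[0,1]$ and $\mu'$ has zero entropy. Hence $|\int\varphi\,d\mu_n|\leq c+\theta$ for large $n$.

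Put $\ve':=\theta\ve/(2C_0)$, and take a smooth non-increasing $\Phi$ with $\Phi(0)=1$ and $\Phi=0$ on $[\ve',1]$. We claim that
\begin{equation}\label{E:bottom}
\liminf_{w\to\infty}\liminf_{n\to\infty}\int\Phi(f_w)\,d\mu_n\geq c .
\end{equation}
Indeed, the entropy of $\cD_w$ with respect to $\mu'$ is $o(w)$. So for small $\delta>0$ and large $w$, there is a $(w,\delta)$-set of $\mu'$-measure at least $1-\delta$. Adding the neighboring arcs gives a union $E$ of at most $3\cdot2^{\delta w}$ arcs with $\liminf_n\mu_n(E)\geq c-\delta$. Since $\mu_n(E\cap\{f_w>2\delta\})\leq3\cdot2^{-\delta w}$, the claim follows.

Choose powers of two $w_n'\to\infty$ with $N_n/w_n'\to\infty$ so slowly that, for large $n$, Proposition~\ref{P:few} applies with $N=N_n$ to all $w\in[w_n',N_n/16]$. Then $w_n'\,\partial\mu_n\to0$. By~\eqref{E:bottom}, we can choose powers of two $w_n<w_n'$ tending to infinity so slowly that $\liminf_n\int\Phi(f_{2^lw_n})\,d\mu_n\geq c$ for every fixed $l$.

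By Proposition~\ref{P:many} there is a fixed $l$ such that, for infinitely many $n$, we have $\mu_n(f_w<\ve')\geq c-2\theta$ with $w:=2^lw_n'$. The set $\{f_w<\ve'\}$ is a $(w,\ve')$-set. For large such $n$, Proposition~\ref{P:few} therefore gives
$$
\Bigl|\int\varphi\,d\mu_n\Bigr|\leq c+\theta\leq\con_{N_n,\ve}(\mu_n)+4\theta+C_0\theta^{-1}N_n\,\partial\mu_n ,
$$
a contradiction.
\end{proof}

\subsection{A key independence property}
We first choose a grid in $\Sigma$ adapted to the scale $w$. Let
$$
\gamma:=\sum_{\ell\text{ prime}}\Bigl(\frac{\operatorname{ord}_\ell p}{\log p}-\frac{\operatorname{ord}_\ell q}{\log q}\Bigr)_+\log\ell .
$$
Without the positive parts this sum would be $0$. None of its terms with $\ell\mid pq$ would vanish, because $\log p/\log q\notin\Q$. Hence $\gamma>0$. Put
$$
a_w:=p^{\lceil w/\log p\rceil},\qquad b_w:=q^{\lfloor w/(\gamma\log q)\rfloor}\,p^{-\lfloor w/(\gamma\log p)\rfloor}.
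$$
Then $a_w\asymp2^w$ and $b_w\asymp1$. If $b_w=b_w'/b_w''$ in lowest terms, then $b_w'\asymp b_w''\asymp2^w$. Put $\kappa:=\lceil1/\gamma\rceil$ and
$$
\Gamma:=\{(i,j)\in\Z^2\colon0\leq\kappa j\leq i\},\qquad s_w(i,j):=a_w^ib_w^j .
$$
The set $\Gamma$ is an additive semigroup, and $s_w(z)\in\Sigma$ for $z\in\Gamma$. We call $i$ the \emph{level} of $(i,j)$, and we call the set of points with a given $j$ a \emph{column}. For a finite non-empty $J\subset\Gamma$, let $t(J)$ be its highest level.

Let $S$ consist of the archimedean place and the primes dividing $pq$, with the usual absolute values. For $v\in S$, the quantity $\log|s_w(z)|_v$ equals $w$ times a linear form in $z$, up to an error $O_z(1)$. So there is a number $h(J)$, non-decreasing in $J$, such that
$$
H_w(J):=\frac{\max_{z\in J}s_w(z)}{\gcd_{z\in J}s_w(z)}=\prod_{v\in S}\max_{z\in J}|s_w(z)|_v=2^{h(J)w+O_J(1)} .
$$
For any two points $(i,j),(i',j')\in J$, possibly equal, we have
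\begin{equation}\label{E:h}
t(J)-\max(i,i')+|j-j'|\leq h(J)\leq t(J).
\end{equation}
The upper bound is clear. For the lower bound, suppose that $j\leq j'$ and put $i^*:=\max(i,i')$. The greatest common divisor over $J$ divides that of $s_w(i^*,j)$ and $s_w(i^*,j')$, which is $s_w(i^*,j)/(b_w'')^{j'-j}$.

\begin{definition}
A finite set $Z\subset\Gamma$ is \emph{free} if $|J|\leq h(J)+1$ for every non-empty $J\subset Z$. For $\tau\geq0$, it is \emph{$(w,\tau)$-dissociated} if the equation $\sum_{z\in Z}c_zs_w(z)=0$ has no non-zero solution in integers with $|c_z|<2^{w-\tau}$.
\end{definition}

We use the following form of the Subspace Theorem (\cite{S}; see also~\cite[Chapter~7]{BG}).

\begin{theorem*}[Schmidt--Schlickewei]
Let $S$ be a finite set of places of $\Q$ containing the archimedean one, and let $\delta>0$. For each $v\in S$, let $L_{v,1},\ldots,L_{v,n}$ be linearly independent rational linear forms in $n$ variables. Then the non-zero $\mathbf x\in\Z^n$ with
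$$
\prod_{v\in S}\prod_{i=1}^n|L_{v,i}(\mathbf x)|_v\leq\bigl(\max_i|x_i|\bigr)^{-\delta}
$$
lie in finitely many proper subspaces of $\Q^n$.
\end{theorem*}

The next proof follows the usual treatment of $S$-unit equations~\cite{Ev}.

\begin{lemma}\label{L:subspace}
If $Z$ is free and $\delta>0$, then $Z$ is $(w,\delta w)$-dissociated for all large $w$.
\end{lemma}

\begin{proof}
Suppose not. Take $J\subset Z$ minimal such that, for some $\delta>0$ and infinitely many $w$, there is a non-trivial relation $\sum_{z\in J}c_zs_w(z)=0$ with $|c_z|<2^{(1-\delta)w}$. Then $n:=|J|-1\geq1$, and by minimality all $c_z$ are non-zero when $w$ is large. The integer vectors $\mathbf x:=(c_zs_w(z))_{z\in J}$ lie in the hyperplane $\sum x_z=0$, which we identify with $\Q^n$ by dropping a coordinate $z_0$.

For $v\in S$, let $z_v\in J$ maximize $|s_w(z)|_v$. Along a subsequence, these points do not depend on $w$. The $n$ forms $x_z$ with $z\neq z_v$ are independent on the hyperplane. By the product formula and $h(J)\geq n$,
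$$
\prod_{v\in S}\prod_{z\neq z_v}|x_z|_v\leq\frac{2^{(1-\delta)nw}}{H_w(J)}=O_J(2^{-\delta nw}),
$$
while $\max|x_z|\leq2^{O_J(w)}$. By the Subspace Theorem, infinitely many of the vectors satisfy one fixed non-trivial relation $\sum_{z\neq z_0}d_zx_z=0$ with integer $d_z$. The numbers $d_zc_z$ then give a non-trivial relation on $J\setminus\{z_0\}$, with coefficients smaller than $2^{(1-\delta/2)w}$. This contradicts minimality.
\end{proof}

For a dissociated set, the first $w$ binary digits of the points $s_w(z)x$ nearly determine a much longer string of digits.

\begin{lemma}\label{L:cover}
Let $Z$ be $(w,\tau)$-dissociated, let $z_0\in Z$ have level $i$, and let $I_z\in\cD_w$ for $z\in Z$. Then the set
$$
\{s_w(z_0)x\colon x\in\T,\ s_w(z)x\in I_z\text{ for all }z\in Z\}
$$
meets at most $2^{(h(Z)+1-|Z|)w+|Z|\tau+O_Z(1)}$ arcs of $\cD_{(t(Z)-i+1)w}$.
\end{lemma}

\begin{proof}
Let $g$ be the greatest common divisor of the $s_w(z)$, and put $m_z:=s_w(z)/g$ and $H:=\max m_z=H_w(Z)$. Let $X$ be the set of $y\in\T$ with $m_zy\in I_z$ for all $z$. We may assume that it contains a point $y_0$. Put $L:=\lceil2^{w-\tau}/(12|Z|)\rceil$ and
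$$
F(y):=\prod_{z\in Z}\ \sum_{0\leq c<L}e\bigl(cm_z(y-y_0)\bigr).
$$
The $L^{|Z|}$ frequencies of $F$ are distinct, so $\int|F|^2\,d\lambda=L^{|Z|}$. If $y$ is within $2^{-w}/H$ of $X$, then $\norm{m_z(y-y_0)}\leq2^{1-w}$ for all $z$. Every phase in the expansion of $F(y)$ is then within $1/6$ of an integer, so $|F(y)|\geq L^{|Z|}/2$. Hence the $2^{-w}/H$-neighborhood of $X$ has Lebesgue measure at most $4L^{-|Z|}$, and $X$ is covered by $O(2^wHL^{-|Z|})$ arcs of length $2^{-w}/H$. Multiplication by $m_{z_0}$ maps each of these to an arc of length $O_Z(2^{-(t(Z)-i+1)w})$. The set in the statement is contained in $m_{z_0}X$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:few}}
Put $d:=\lceil2\sqrt{N/w}\,\rceil\geq8$, $T:=\lceil2\kappa d/\theta\rceil$, and
$$
W:=\{(di,dj)\in\Gamma\colon i,j\in\Z,\ i<T\}.
$$
Then $|W|\geq T^2/(2\kappa)\geq dT/\theta$ and $dTw\leq27\kappa N/\theta$. For given $\theta$ and $\rho$ there are finitely many possible sets $W$. By~\eqref{E:h}, a free subset of $W$ has at most $dT$ points.

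Let $J$ be a minimal non-free subset of $W$, so that $|J|>h(J)+1$. It has at least two points, so $h(J)\geq d$ by~\eqref{E:h}. Again by~\eqref{E:h}, it meets at most $h(J)/d+1\leq2h(J)/d$ columns. Some column therefore contains more than $d/2$ points of $J$. Removing a point from $J$ gives a free set $Z$, and the lowest point $z_0$ of $Z$ in this column has level $i$ with
\begin{equation}\label{E:circuit}
t(Z)-i\geq d(d/2-2)\geq d^2/4\geq N/w,\qquad h(Z)+1-|Z|<1 .
\end{equation}
Thus every subset of $W$ with more than $dT$ points contains a free set $Z$ with a point $z_0$ satisfying~\eqref{E:circuit}.

Let $E$ be a $(w,\ve)$-set. For each such pair $(Z,z_0)$ in $W$, consider the arcs of $\cD_N$ that meet $\{s_w(z_0)x\colon s_w(z)x\in E\text{ for all }z\in Z\}$. Let $E'$ be the union of all these arcs over all pairs. By Lemma~\ref{L:subspace} with $\delta=1/(dT)$ and Lemma~\ref{L:cover}, the set $E'$ consists of at most $2^{\ve dTw+3w}$ arcs once $w$ is large in terms of $\theta$ and $\rho$.

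By construction, for every $x$ there are at most $dT\leq\theta|W|$ points $z\in W$ with $s_w(z)x\in E\setminus E'$. We integrate this over $x$ and use~\eqref{E:defect}, noting that $\log s_w(z)\leq2dTw$ on $W$ for large $w$. This gives $\mu(E\setminus E')\leq\theta+2dTw\,\partial\mu$. The proposition follows with $C_0:=54\kappa$. \qed

\subsection{Proof of Proposition~\ref{P:many}}
The idea is that $f_{Rw}$ is bounded by the average of $f_w$ over many different sets of $R$ dilates, and we may choose the best set. Fluctuations of $f_w$ from one dilate to another thus lower the mean of $f_{Rw}$, and the total available decrease is at most $1$. Throughout, $R$ is a power of $2$.

\subsubsection*{Step 1: Frames}
Let $Y:=[0,1]^\Gamma$. For a probability measure $\mu$, define $\xi_w(x)\in Y$ by $\xi_w(x)(z):=f_w(s_w(z)x)$. For a finite set $Z\subset\Gamma$ and $\xi\in Y$, put $A_Z(\xi):=\E_{z\in Z}\,\xi(z)$.

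A \emph{frame of length $R$} is a set $Z\subset\Gamma$ with $|Z|=R$, $(0,0)\in Z$, and $t(Z)=R-1$. We claim that a $(w,\tau)$-dissociated frame satisfies
\begin{equation}\label{E:frame}
\int\bigl(f_{Rw}-A_Z(\xi_w)-\tau/w\bigr)_+\,d\mu=O_Z(1/w).
\end{equation}
For $u>0$, consider the set where $Rwf_{Rw}>w\sum_{z\in Z}\xi_w(z)+R\tau+u$. Fix the arcs $I_z\in\cD_w$ containing the points $s_w(z)x$. By~\eqref{E:h} and Lemma~\ref{L:cover}, the corresponding part of this set is covered by $O_Z(2^{R\tau})$ arcs of $\cD_{Rw}$, each of measure at most $2^{-R\tau-u}\prod_z2^{-wf_w(I_z)}$. Since $\sum_{I\in\cD_w}2^{-wf_w(I)}\leq2$, the whole set has measure $O_Z(2^{-u})$. Integrating over $u$ proves~\eqref{E:frame}.

Let $\Pi_n$ be the sum, over the powers of two $w\in[w_n,w_n')$, of the distributions of $\xi_w$ under $\mu_n$. For $z\in\Gamma$, let $\sigma_z\xi:=\xi(\cdot+z)$ be the shift. Since $\sigma_z\xi_w(x)=\xi_w(s_w(z)x)$, estimate~\eqref{E:defect} gives
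\begin{equation}\label{E:shift}
\norm{(\sigma_z)_*\Pi_n-\Pi_n}=O_z(w_n'\,\partial\mu_n)\to0 .
\end{equation}
Write $Z_0:=\{0,\ldots,R-1\}\times\{0\}$ and $A:=A_{Z_0}$. Suppose that $G\colon Y\to[0,1]$ is continuous and that, for large $w$ and uniformly in $\mu$,
\begin{equation}\label{E:G}
\int\bigl(f_{Rw}-G(\xi_w)\bigr)_+\,d\mu=O(1/w).
\end{equation}
Then $\int(A-G)(\xi_w)\,d\mu\leq\int(f_w-f_{Rw})\,d\mu+O(1/w+w\,\partial\mu)$, where the constants may depend on $R$ and $G$. The main terms telescope when we sum over $w$, so
\begin{equation}\label{E:gain}
\int(A-G)\,d\Pi_n\leq\log R+o(1).
\end{equation}

\subsubsection*{Step 2: Three explicit frames}
Fix a power of two $R_0\geq\kappa+2$. Let $m$ be a power of two and $R:=R_0m$. The set $Z_0$ is the union of the segments
$$
\Lambda_\alpha:=\{(\alpha m+u,0)\colon0\leq u<m\},\qquad0\leq\alpha<R_0 .
$$
Put $\Lambda':=\Lambda_{R_0-1}+(0,m)$. Let $Z_1$ and $Z_2$ be the frames obtained from $Z_0$ by replacing $\Lambda_{R_0-1}$ and $\Lambda_{R_0-2}$, respectively, with $\Lambda'$.

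These three frames are $(w,\tau)$-dissociated for a large constant $\tau$ that depends on $R$ but not on $w$. This is clear for any set with at most one point on each level, since the highest non-zero term of a relation dominates the others. It remains to treat $Z_2$. In a relation on $Z_2$, the segments $\Lambda_{R_0-1}$ and $\Lambda'$ contribute $a_w^{R-m}(X+X'b_w^m)$, where $X$ and $X'$ are integers of size $O_R(2^{mw-\tau})$. For large $\tau$ they are smaller than the numerator and the denominator of $b_w^m$. Unless $X=X'=0$, this contribution is therefore non-zero, with absolute value at least $a_w^{R-m}/(b_w'')^m\gg_R2^{(R-2m)w}$. The remaining terms contribute only $O_R(2^{(R-2m)w-\tau})$. So $X=X'=0$, and the first case shows that all coefficients vanish.

By~\eqref{E:frame}, the function $G=\min(A,A_{Z_j})$ satisfies~\eqref{E:G} for $j=1,2$. Also $\int(A-A_{Z_j})\,d\Pi_n\to0$ by~\eqref{E:shift}. Hence~\eqref{E:gain} gives
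\begin{equation}\label{E:exchange}
\int|A-A_{Z_j}|\,d\Pi_n\leq2\log(R_0m)+o(1),\qquad j=1,2 .
\end{equation}
For $m=1$, this bounds $\int|\xi(z)-\xi(z')|\,d\Pi_n$ for one pair with $z-z'=(0,1)$ and one pair with $z-z'=(1,1)$. These vectors generate $\Z^2$. Translating far into $\Gamma$ by means of~\eqref{E:shift} and using the triangle inequality, we get
\begin{equation}\label{E:BV}
\sup_n\int\osc_W\,d\Pi_n<\infty\quad\text{for every finite }W\subset\Gamma,
\end{equation}
where $\osc_W(\xi):=\max_W\xi-\min_W\xi$.

\subsubsection*{Step 3: A limit measure}
Let $Y^*\subset Y$ be the open set of non-constant functions. By~\eqref{E:BV}, the measures $\Pi_n$ are uniformly bounded on compact subsets of $Y^*$. We pass to a subsequence along which their restrictions to $Y^*$ converge vaguely to a Radon measure $\Pi$, possibly infinite. For a continuous function $\Psi$ on $Y$, the following hold.
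\begin{enumerate}[(a)]
\item If $\Psi\geq0$, then $\int\Psi\,d\Pi\leq\liminf\int\Psi\,d\Pi_n$. In particular, every $\osc_W$ is $\Pi$-integrable.
\item If $\Psi=O(\osc_W^2)$ for some $W$, then $\int\Psi\,d\Pi_n\to\int\Psi\,d\Pi$.
\item If $\Psi=O(\osc_W)$ for some $W$, then $\int\Psi\circ\sigma_z\,d\Pi=\int\Psi\,d\Pi$ for all $z\in\Gamma$.
\end{enumerate}
Property (a) is standard. For (b), the set $\{\osc_W\geq\delta\}$ is compact in $Y^*$, and by~\eqref{E:BV} its complement contributes $O(\delta)$. For (c), multiply $\Psi$ by a continuous function of $\osc_W$ that vanishes near $0$. The product and its shift have compact support in $Y^*$, so~\eqref{E:shift} applies; then remove the cutoff by dominated convergence.

By (c), the integral $\int(\xi(z)-\xi(z'))\,d\Pi$ depends only on $z-z'$, and it defines a homomorphism $\chi\colon\Z^2\to\R$. By (a) and~\eqref{E:exchange}, both $\chi(0,m)$ and $\chi(m,m)$ are $O(1+\log m)$ when $m$ is a power of two. Hence $\chi=0$, that is,
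\begin{equation}\label{E:flux}
\int\bigl(\xi(z)-\xi(z')\bigr)\,d\Pi=0\quad\text{for all }z,z'\in\Gamma .
\end{equation}

Let $B_R:=\min_ZA_Z$, where $Z$ ranges over the finitely many free frames of length $R$. By~\eqref{E:h}, the frame $Z_0$ is free, so $B_R\leq A$. By Lemma~\ref{L:subspace} and~\eqref{E:frame}, the function
$$
G_\delta:=\min(A,B_R+\delta)
$$
satisfies~\eqref{E:G} for every $\delta>0$. Using~\eqref{E:gain} and (a), and letting $\delta\to0$, we obtain
\begin{equation}\label{E:AB}
\int(A-B_R)\,d\Pi\leq\log R .
\end{equation}

\subsubsection*{Step 4: A large family of free frames}
Let $k,m,K$ be powers of two with $2\leq k\leq m$ and $K\geq2(L+2)$, where $L:=8\kappa k$. Put $R:=Km$ and $\zeta:=(L+2)/K\leq1/2$. Let $\cQ$ be the family of squares
$$
(\alpha m,8\beta m)+\{0,\ldots,m-1\}^2,\qquad L<\alpha<K-1,\quad0\leq\beta<k,
$$
and let
$$
F:=\{(i,0)\colon0\leq i<Lm\}\cup\{(i,j)\colon R-m\leq i<R,\ j\in\{0,8m\}\}.
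$$
All these sets lie in $\Gamma$. We claim that if $Z$ consists of $F$ together with $m/k$ points on distinct levels from each $Q\in\cQ$, then $Z$ is a free frame of length $R$.

Counting points shows that $Z$ is a frame. It lies in the $k$ \emph{bands} $\{8\beta m\leq j<8\beta m+m\}$, and points of $Z$ in the same band have distinct levels. The number $n(i)$ of points of $Z$ of level less than $i$ satisfies $i-2m\leq n(i)\leq i$ for $0\leq i\leq R$, and $n(i)=i$ for $i\leq Lm$.

Let $J\subset Z$ be non-empty, with highest level $t$ and a lowest point $z$ of level $i$. Then
\begin{equation}\label{E:count}
|Z\cap\{i\leq\text{level}\leq t\}|\leq t-i+1+2m ,
\end{equation}
and $h(J)\geq t-i$ by~\eqref{E:h}. If $J$ lies in one band, or if $i<Lm$, then $|J|\leq t-i+1$ and we are done. Otherwise $i\geq(L+1)m$, and we let $i'$ be the lowest level of a point of $J$ outside the band of $z$.

If $i'\leq i+5m$, then~\eqref{E:h} gives $h(J)\geq t-i'+7m\geq t-i+2m$, which suffices by~\eqref{E:count}. If $i'>i+5m$, then $[i,i')$ contains four intervals $[\alpha m,(\alpha+1)m)$ with $L<\alpha<K-1$. Each of them holds the levels of at least $m/2$ points of $Z$ outside the band of $z$, and these points are not in $J$. So~\eqref{E:count} gives $|J|\leq t-i+1$. This proves the claim.

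We now choose the points according to $\xi$. Let $\psi(\rho):=\min(1,k\rho)$. For an $m\times m$ square $Q\subset\Gamma$ and $u\in[0,1]$, let $\rho_Q(u)$ be the proportion of $z\in Q$ with $\xi(z)\leq u$, and put
$$
g_Q(\xi):=\int_0^1\bigl(1-\psi(\rho_Q(u))\bigr)\,du .
$$
This is the mean of the $m^2/k$ smallest values of $\xi$ on $Q$, so it is continuous in $\xi$. On each level of $Q$ take a point minimizing $\xi$, and keep the $m/k$ of these points with the smallest values. At least a proportion $\rho_Q(u)$ of the levels contain a point with $\xi\leq u$. Hence at least a proportion $\psi(\rho_Q(u))$ of the kept points have $\xi\leq u$, and the mean of $\xi$ over them is at most $g_Q$. By the claim,
\begin{equation}\label{E:B}
B_R\leq(1-\zeta)\,\E_{Q\in\cQ}\,g_Q+\zeta A_F .
\end{equation}

Define
$$
\Delta_k(m):=\int(A_Q-g_Q)\,d\Pi=\iint_0^1\bigl(\psi(\rho_Q(u))-\rho_Q(u)\bigr)\,du\,d\Pi\geq0 .
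$$
By (a) and (c), this is finite and independent of the position of $Q$. From~\eqref{E:flux}, \eqref{E:AB}, and~\eqref{E:B} we get $(1-\zeta)\Delta_k(m)\leq\log(Km)$. Taking $K$ as small as allowed gives
\begin{equation}\label{E:Delta}
\Delta_k(m)\leq2\log m+O_k(1).
\end{equation}

Write $\omega(z-z'):=\int|\xi(z)-\xi(z')|\,d\Pi$. This is a symmetric subadditive function on $\Z^2$. For $k=2$ we have $\psi(\rho)-\rho\geq\rho(1-\rho)$, and so $\E_{y,y'\in Q}\,\omega(y-y')\leq2\Delta_2(m)$. If $|z|\leq m/2$, we average the inequality $\omega(z)\leq\omega(y+z-y')+\omega(y'-y)$ over $y\in Q\cap(Q-z)$ and $y'\in Q$, and obtain $\omega(z)\leq16\Delta_2(m)$. Thus
\begin{equation}\label{E:omega}
\omega(z)=O(\log(2+|z|))\quad\text{for }z\in\Z^2 .
\end{equation}

\subsubsection*{Step 5: The best frame rarely exceeds a typical value}
We show that for every $\eta>0$ there are $R\geq2$ and a finite set $Q'\subset\Gamma$ with
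\begin{equation}\label{E:loss}
\int\E_{z\in Q'}\bigl(B_R-\xi(z)\bigr)_+\,d\Pi\leq\eta\log R .
\end{equation}
Keep the notation of Step~4, with $k\geq4$, and let $Q,Q'\in\cQ$. Writing $\rho=\rho_Q(u)$ and $\rho'=\rho_{Q'}(u)$, we have
$$
\E_{z\in Q'}\bigl(g_Q-\xi(z)\bigr)_+\leq\int_0^1\rho'\bigl(1-\psi(\rho)\bigr)\,du .
$$
Moreover,
\begin{equation}\label{E:jensen}
\rho'\bigl(1-\psi(\rho)\bigr)\leq\frac4k\bigl(\psi(\rho')-\rho'\bigr)+\Bigl[2\psi\Bigl(\frac{\rho+\rho'}2\Bigr)-\psi(\rho)-\psi(\rho')\Bigr].
\end{equation}
Indeed, both terms on the right are non-negative. If $\rho'<2/k$, the first is at least $\rho'$. If $\rho'\geq2/k$, the second equals $1-\psi(\rho)$.

After a translation, which is harmless by (c), the squares $Q$ and $Q'$ are among the $K^2$ squares $Q''$ of side $m$ that tile an $R\times R$ square $Q^*\subset\Gamma$. By concavity, the bracket in~\eqref{E:jensen} is at most $K^2\bigl(\psi(\rho_{Q^*})-\E_{Q''}\psi(\rho_{Q''})\bigr)$. Since $\rho_{Q^*}=\E_{Q''}\rho_{Q''}$, the integral of this expression with respect to $du\,d\Pi$ is $K^2(\Delta_k(R)-\Delta_k(m))$. Using~\eqref{E:B}, and~\eqref{E:omega} for the points of $F$, we conclude that the left side of~\eqref{E:loss} is at most
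$$
\frac4k\Delta_k(m)+K^2\bigl(\Delta_k(Km)-\Delta_k(m)\bigr)+O(\zeta\log R),
$$
where the implied constant does not depend on $k,K,m$.

By~\eqref{E:Delta}, infinitely many powers $m$ of $K$ satisfy $\Delta_k(Km)-\Delta_k(m)\leq3\log K$. Along them, the last display is at most $(8/k+O(\zeta)+o(1))\log R$. Choosing first $k$, then $K$, and then $m$ large proves~\eqref{E:loss}.

\subsubsection*{Step 6: Conclusion}
Take $R=2^r$ and $Q'$ as in~\eqref{E:loss}, with $\eta\norm{\Phi'}_\infty\leq\theta$. Let
$$
X_n:=\sum_{0\leq l<r}\int\bigl(\Phi(f_{2^lw_n'})-\Phi(f_{2^lw_n})\bigr)\,d\mu_n=\sum_w\int\bigl(\Phi(f_{Rw})-\Phi(f_w)\bigr)\,d\mu_n ,
$$
where $w$ ranges over the powers of two in $[w_n,w_n')$. The function $\Phi$ is Lipschitz and non-increasing, and $G_\delta$ satisfies~\eqref{E:G}. Together with~\eqref{E:shift}, this gives
$$
X_n\geq\int\bigl(\Phi(G_\delta)-\Phi(A)\bigr)\,d\Pi_n+\int\bigl(\Phi(A)-\E_{z\in Z_0}\Phi(\xi(z))\bigr)\,d\Pi_n-o(1).
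$$
The first integrand is non-negative, and the second is $O(\osc_{Z_0}^2)$ by Taylor's formula. Applying (a) and (b), and then letting $\delta\to0$, we get
$$
\liminf_{n\to\infty}X_n\geq\int\bigl(\Phi(B_R)-\E_{z\in Z_0}\Phi(\xi(z))\bigr)\,d\Pi .
$$
By (c), the integral $\int(\Phi(\xi(z))-\Phi(\xi(z')))\,d\Pi$ is an additive function of $z-z'$. By~\eqref{E:omega} it grows at most logarithmically, so it vanishes. We may therefore replace $Z_0$ by $Q'$ in the last display, and~\eqref{E:loss} yields
$$
\liminf_{n\to\infty}X_n\geq-\norm{\Phi'}_\infty\int\E_{z\in Q'}\bigl(B_R-\xi(z)\bigr)_+\,d\Pi\geq-\theta r .
$$
This proves Proposition~\ref{P:many}, and with it Theorem~\ref{T:equi}. \qed

\begin{thebibliography}{99}

\bibitem{BG} E.~Bombieri and W.~Gubler. \emph{Heights in Diophantine Geometry}. Cambridge University Press, 2006.

\bibitem{Bo} J.~Bourgain. Ruzsa's problem on sets of recurrence. \emph{Israel J. Math.} \textbf{59} (1987), 150--166.

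\bibitem{BLMV} J.~Bourgain, E.~Lindenstrauss, P.~Michel, and A.~Venkatesh. Some effective results for $\times a\times b$. \emph{Ergodic Theory Dynam. Systems} \textbf{29} (2009), 1705--1722.

\bibitem{ELMV} M.~Einsiedler, E.~Lindenstrauss, P.~Michel, and A.~Venkatesh. The distribution of periodic torus orbits on homogeneous spaces. arXiv:math/0607815.

\bibitem{Ev} J.-H.~Evertse. On sums of $S$-units and linear recurrences. \emph{Compositio Math.} \textbf{53} (1984), 225--244.

\bibitem{FHK} N.~Frantzikinakis, B.~Host, and B.~Kra. Bohr recurrence and density of non-lacunary semigroups of $\N$. arXiv:2406.01353.

\bibitem{FM} N.~Frantzikinakis and R.~McCutcheon. Ergodic theory: recurrence. arXiv:0705.0033.

\bibitem{F} H.~Furstenberg. Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation. \emph{Math. Systems Theory} \textbf{1} (1967), 1--49.

\bibitem{Hoc} M.~Hochman. A short proof of Host's equidistribution theorem. arXiv:2103.08938.

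\bibitem{Ho} B.~Host. Nombres normaux, entropie, translations. \emph{Israel J. Math.} \textbf{91} (1995), 419--428.

\bibitem{J} A.~Johnson. Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers. \emph{Israel J. Math.} \textbf{77} (1992), 211--240.

\bibitem{Kad} S.~Kadyrov. Nonconcentration for circle endomorphisms and lacunary Kazhdan sets. arXiv:2612.50253.

\bibitem{KM} T.~Kamae and M.~Mend\`es France. Van der Corput's difference theorem. \emph{Israel J. Math.} \textbf{31} (1978), 335--342.

\bibitem{Kat} Y.~Katznelson. Chromatic numbers of Cayley graphs on $\Z$ and recurrence. \emph{Combinatorica} \textbf{21} (2001), 211--219.

\bibitem{Kr} I.~K\v r\'\i\v z. Large independent sets in shift-invariant graphs: solution of Bergelson's problem. \emph{Graphs Combin.} \textbf{3} (1987), 145--158.

\bibitem{L} Z.~Liu. Weak mixing and non-recurrence along finitely generated multiplicative semigroups of $\N$. arXiv:2610.33710.

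\bibitem{R} D.~Rudolph. $\times2$ and $\times3$ invariant measures and entropy. \emph{Ergodic Theory Dynam. Systems} \textbf{10} (1990), 395--406.

\bibitem{S} H.~P.~Schlickewei. The $p$-adic Thue--Siegel--Roth--Schmidt theorem. \emph{Arch. Math.} \textbf{29} (1977), 267--270.

\end{thebibliography}

\end{document}
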